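\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bc}{\mathbf c}
\newcommand{\bj}{\mathbf j}
\newcommand{\bx}{\mathbf x}
\newcommand{\bL}{\mathbf L}
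\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}

\title[Energy cascades for coupled NLS systems]
{Energy cascades for non-integrable systems of coupled cubic NLS equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two cubic Schr\"odinger equations on the circle, coupled through their densities,
have solutions whose $H^s$ norm ($s>0$, $s\neq1$) goes from arbitrarily small to arbitrarily large,
unless the system is decoupled or is the Manakov system. More precisely, the rescaled $H^s$ spectrum of a
small amplitude solution can pass from any finite measure to any other, subject only to the conservation
of energy and momentum. The mechanism is Arnold diffusion: a horseshoe carried by low modes
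steers the phase of a single resonance between many high modes.
\end{abstract}

\keywords{Growth of Sobolev norms, coupled Schr\"odinger equations, Arnold diffusion, Birkhoff normal form, integrability.}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Schr\"odinger systems on the circle $\T=\R/2\pi\Z$
\begin{equation}\label{NLS}
\begin{dcases}
i\partial_tu+\partial_{xx}u=(\alpha|u|^2+\beta|v|^2)u,&\quad (t,x)\in\R\times\T,\\
i\partial_tv+\partial_{xx}v=(\beta|u|^2+\gamma|v|^2)v,
\end{dcases}
\end{equation}
where $\alpha,\beta,\gamma$ are real. With the normalized measure on $\T$, the Hamiltonian is
\[
H=\int_\T |u_x|^2+|v_x|^2+\frac\alpha2|u|^4+\beta|u|^2|v|^2+\frac\gamma2|v|^4 ,
\]
and smooth data give global smooth solutions. We write $U=(u,v)$, we denote by $u_j,v_j$ the Fourier
coefficients, and we set
\[
\|U\|_{H^s}^2=\sum_{j\in\Z}(1+j^2)^s(|u_j|^2+|v_j|^2).
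\]

The system is integrable when $\beta=0$, and when $\alpha=\beta=\gamma$ (the Manakov system \cite{Ma}).
In the other cases Zakharov and Schulman \cite{ZS} found an obstruction to integrability. These are the cases
\begin{equation}\label{NI}
\beta\neq0\quad\text{and}\quad(\alpha,\gamma)\neq(\beta,\beta).
\end{equation}
They include the system $\alpha=\gamma=0$, $\beta=1$, for which Gr\'ebert, Paturel and Thomann \cite{GPT}
found beating solutions, and Gr\'ebert and Vila\c ca Da Rocha \cite{GV} found linearly unstable tori.
These phenomena preserve each $|u_j|^2+|v_j|^2$ to leading order, so they do not tell whether energy can travel from one
scale to another. We show that it can, in every non-integrable case.

\begin{theorem}\label{growth}
Assume \eqref{NI} and let $s>0$, $s\ne1$. For all $\delta,M>0$ there exist a smooth solution of \eqref{NLS}
and a time $T>0$ such that
\[
\|U(0)\|_{H^s}<\delta\quad\text{and}\quad\|U(T)\|_{H^s}>M .
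\]
\end{theorem}

In fact we determine all the possible transfers. The $H^s$ spectrum of $U$ at scale $N$ is the measure on $\R$
\[
\cS_N^s(U)=\sum_{j\in\Z}(1+j^2)^s(|u_j|^2+|v_j|^2)\,\delta_{j/N}.
\]
Let $\mu_0,\mu_1$ be finite nonnegative measures on $\R$. We say that \emph{$\mu_0$ leads to $\mu_1$ in $H^s$} if
there are smooth solutions $U^l$ of \eqref{NLS}, times $T_l>0$ and scales $N_l\to\infty$ such that
\[
\sup_{[0,T_l]\times\T}|U^l|\to0,\qquad \cS^s_{N_l}(U^l(0))\to\mu_0,\qquad \cS^s_{N_l}(U^l(T_l))\to\mu_1 .
\]
Measures are tested against bounded continuous functions, so the total masses converge too.

\begin{theorem}\label{spectra}
Assume \eqref{NI} and let $s>0$.
\begin{enumerate}[(i)]
\item If $s\notin\{\frac12,1\}$, every $\mu_0$ leads to every $\mu_1$ in $H^s$.
\item In $H^1$, $\mu_0$ leads to $\mu_1$ if and only if $\mu_0(\R)=\mu_1(\R)$.
\item In $H^{1/2}$, $\mu_0$ leads to $\mu_1$ if and only if
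\[
\Big|\int\sgn\,d\mu_0-\int\sgn\,d\mu_1\Big|\le\mu_0(\{0\})+\mu_1(\{0\}).
\]
\end{enumerate}
\end{theorem}

The conditions in (ii) and (iii) express the conservation of energy and of momentum.
As a consequence we can classify the stable systems, with any number of components.

\begin{corollary}\label{class}
Let $(\beta_{pq})$ be a real symmetric matrix and $s\ge2$ an integer. The origin is Lyapunov stable in $H^s(\T)$ for
\[
i\partial_tu_p+\partial_{xx}u_p=\sum_q\beta_{pq}|u_q|^2u_p
\]
if and only if, after a permutation of the indices, the matrix is block diagonal and each block has equal entries,
that is, if and only if the system is a product of scalar and vector Manakov equations.
\end{corollary}

The growth of Sobolev norms is one of Bourgain's problems on Hamiltonian PDEs \cite{Bo1}.
For the cubic NLS on $\T^2$ the analogue of Theorem \ref{growth} is due to Colliander, Keel, Staffilani, Takaoka and Tao
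\cite{CKSTT}; see \cite{GK,GHP,BGL} for time estimates and other equations on $\T^2$. Chen has recently
obtained unbounded orbits there \cite{Ch1,Ch2}. These constructions rest on resonant rectangles, which do not exist in $\Z$.
On the circle, large growth is known for equations with at most linear dispersion \cite{GG,MM,Ch3}, and for equations whose
nonlinearity and potential are chosen for the purpose \cite{Gi}. Bounded exchanges occur for the quintic NLS \cite{GT}.
We have not found in the literature a result like Theorem \ref{growth} for any of the systems \eqref{NLS}.

The difficulty is that the nontrivial resonances in dimension one involve at least six waves. They are much weaker than the
quartic terms, which in general push the frequencies out of resonance as soon as a small part of the mass has moved.
For scalar equations with a cubic term this effect makes most small solutions stable over very long times \cite{Bo2,BFG}.

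\medskip

Our proof uses three resonances which have one mode in common. Two of them involve only low modes. They behave like a pendulum
coupled to a rotor, and they produce a transverse homoclinic orbit. The third one has very high order. It converts all the high
modes of the initial spectrum into those of the final spectrum, at a rate proportional to the sine of an angle $\psi$.
Each homoclinic excursion shifts the phase of the common mode, hence $\psi$. By choosing when the excursions occur we keep
$\sin\psi$ positive on average, however weak the third resonance is.

Section \ref{secabs} contains this steering argument in abstract form. It is a version of Arnold's mechanism \cite{Ar}.
The idea of choosing an itinerary in a horseshoe in order to drive a slow variable is taken from \cite{GeT,BrG,TWZ}.
Horseshoes in resonant normal forms of PDEs were found in \cite{GGMP}, and auxiliary modes are used as (quasi-periodic)
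controls in \cite{Ch2}. Section \ref{secBNF} describes the normal form and Section \ref{secapp} proves the theorems.
The three resonances are constructed in Appendix \ref{app}. There we show that the six-wave obstruction of \cite{ZS} propagates
to all orders, and we remove the unwanted resonances by congruences. The latter is an arithmetic form of the generic choice
of modes made in \cite{CKSTT,PP}.

\medskip

Let us finally state what is not proved here. The solution in Theorem \ref{growth} depends on $M$, and we do not estimate $T$ in terms
of $M/\delta$. Whether \eqref{NLS} has a single orbit which is unbounded in $H^s$ remains open.

\section{An abstract diffusion theorem}\label{secabs}

In this section a dot denotes the derivative with respect to a time $\tau$.

\subsection{Setting}
Fix real numbers $a\ne0$, $\kappa_1\neq0$ and $g$ with $|g|\ge100|a|$. We consider the Hamiltonian
\[
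K(y,\phi)=-\frac g2(y_1^2+y_2^2)-ay_1y_2+\om y_2+\kappa_1\cos\phi_1+\kappa_2\cos\phi_2 ,
\]
together with a passive angle $\psi$:
\begin{equation}\label{model}
\begin{aligned}
\dot y_1&=\kappa_1\sin\phi_1,&\quad \dot\phi_1&=-gy_1-ay_2,\\
\dot y_2&=\kappa_2\sin\phi_2,&\quad \dot\phi_2&=\om-ay_1-gy_2,&\quad \dot\psi&=\om'-a(y_1+y_2).
\end{aligned}
\end{equation}
We call \eqref{model} the \emph{model} and write it $\dot X=F(X)$, with $X=(y,\phi_1,\phi_2,\psi)\in\R^5$.
Periodic and homoclinic orbits are understood modulo $2\pi$ in $\phi_1,\phi_2$.

\begin{lemma}\label{melnikov}
There exists $\om>0$ such that, for every small $\kappa_2\ne0$, one can choose $E_0$ and $\om'$ with the following properties.
\begin{enumerate}[(i)]
\item The level $\{K=E_0\}$ contains a hyperbolic periodic orbit $\Gamma$ with positive multipliers, and an orbit
homoclinic to $\Gamma$ which is transverse in this level. On both of them $\dot\phi_2>0$, and $\phi_2$ increases by $2\pi$ in one period of $\Gamma$.
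\item Along $\Gamma$ the angle $\psi$ is periodic, with oscillation at most $1/10$.
\item Along the homoclinic orbit, the increments of $\psi$ between consecutive crossings of $\{\phi_2\in2\pi\Z\}$
have a sum $\Delta$ with $0<|\Delta|\le1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa_2=0$, then $y_2$ is constant and $\ddot\phi_1=-g\kappa_1\sin\phi_1$. Let $q(\tau)$ be a separatrix of this pendulum, along
which $\phi_1$ increases by $2\pi$. We take $y_2=0$ and we let $E_0$ be the corresponding value of $K$. Then
$\phi_2=\phi^0+\om\tau+\frac agq(\tau)$, which has a positive derivative if $\om$ is large. Near these orbits we use $\phi_2$ as
time on $\{K=E_0\}$. We obtain a periodic perturbation, of size $\kappa_2$, of a planar Hamiltonian system with a homoclinic loop.

The pendulum energy $K_1=-\frac g2(y_1+\frac agy_2)^2+\kappa_1\cos\phi_1$ satisfies
$\dot K_1=\kappa_2\frac ag\dot\phi_1\sin\phi_2$. The Melnikov function is therefore
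\[
\phi^0\mapsto\frac ag\,\mathrm{Im}\Big(e^{i\phi^0}\int_\R\dot q(\tau)\,e^{iaq(\tau)/g}\,e^{i\om\tau}\,d\tau\Big).
\]
The integral is the Fourier transform of a nonzero function with exponential decay, so its real zeros are isolated. We fix a large $\om$
which is not one of them. The Melnikov function then has simple zeros, and (i) follows from the Poincar\'e--Melnikov theorem
(see \cite{HM}). As $\kappa_2\to0$ the two orbits converge to unperturbed ones, and the homoclinic orbit approaches $\Gamma$ at a uniform exponential rate.

Next we observe that
\[
\frac d{d\tau}\Big(\psi-\frac ag\phi_1\Big)=\om'-a\Big(1-\frac ag\Big)y_2 .
\]
We choose $\om'$ so that the right-hand side has zero mean on $\Gamma$. On $\Gamma$, both $y_2$ and the oscillation of $\phi_1$
are $O(\kappa_2)$, which gives (ii). On the homoclinic orbit, each increment of $\psi-\frac ag\phi_1$ tends to zero with $\kappa_2$,
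and these increments are dominated by a fixed geometric sequence. Hence $\Delta\to2\pi a/g$, which gives (iii).
\end{proof}

We fix such parameters, and we choose $y_*$ so that $|y|\le y_*-3$ on the two orbits.

\subsection{Hypotheses}
Let $\cO$ be an open subset of a Banach space. On $\{|y|<y_*\}\times\cO$ we consider a system
\begin{equation}\label{pert}
\dot X=F(X)+G(\tau,X,w),\qquad \dot w=G'(\tau,X,w),
\end{equation}
whose right-hand side is continuous, and locally Lipschitz in $(X,w)$. Let $\delta>0$.

\smallskip
\noindent{\bf Hypothesis A1.} We have $|G|\le\delta$, and $G$ is $\delta$-Lipschitz in $(X,w)$.

\smallskip
\noindent{\bf Hypothesis A2.} Any two solutions defined on an interval $[\tau_0,\tau_1]$ satisfy
\[
\|w-\tilde w\|(\tau_1)\le\|w-\tilde w\|(\tau_0)+\delta\int_{\tau_0}^{\tau_1}\big(|X-\tilde X|+\|w-\tilde w\|\big)\,d\tau .
\]

Note that $G'$ need not be small: Hypothesis A2 allows fast isometric motion of $w$. We set
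\[
\cD=\{|y|<y_*,\ |K-E_0|<\delta\}\times\cO .
\]

\subsection{Statement and proof}

\begin{theorem}\label{steer}
There exist $\delta,C>0$, depending only on the model, with the following property. If Hypotheses A1 and A2 hold and $w_0\in\cO$,
then \eqref{pert} has a solution with $w(0)=w_0$ and $K(X(0))=E_0$ which satisfies
\begin{equation}\label{drift}
|y(\tau)|\le y_*-1\quad\text{and}\quad\int_0^\tau\sin\psi\ge\frac\tau4-C
\end{equation}
on its maximal interval of existence $[0,\tau_*)$ in $\cD$.
\end{theorem}

\begin{proof}
\emph{Step 1: coordinates.} Let $f$ be the return map of the model to the section $\{\phi_2\in2\pi\Z\}$ in the level $E_0$. It acts on $(y_1,\phi_1)$.
The orbit $\Gamma$, of period $T_0$, gives a fixed point with eigenvalues $\lambda>1$ and $\lambda^{-1}$. We choose coordinates
$\xi=(\xi_1,\xi_2)$ centered at this point, in which the local unstable and stable manifolds are $\{\xi_2=0\}$ and $\{\xi_1=0\}$.

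A nearby point $X$ is the image of a point $X'$ of the section under the model flow at some time $\bc_2$. We describe $X$ by
$\xi=\xi(X')$, $E=K(X)$ and $\bc=(\bc_1,\bc_2)$, where $\bc_1=\psi(X')$. On $\{E=E_0\}$, the model flow at time $lT_0+\tau'$ is the
$l$-th iterate of
\[
\hat f(\xi,\bc)=(f(\xi),\bc+\mathbf t(\xi)),
\]
followed by the translation of $\bc_2$ by $\tau'$. Here $\mathbf t_1$ is the increment of $\psi$ during one return, and $\mathbf t_2$ is $T_0$ minus
the return time. Thus $\mathbf t(0)=0$. Since $1$ is not an eigenvalue of $Df(0)$, we can add to $\bc$ a function of $\xi$, linear near $0$, and
assume that $D\mathbf t(0)=0$.

\smallskip
\emph{Step 2: two moves of the model.} Let $r>0$ be small. An \emph{arc} is the graph over $|\xi_1|\le r$ of a $1$-Lipschitz map
$\xi_1\mapsto(\xi_2,\bc)$ with $|\xi_2|\le r$. A \emph{move of length $l$} is a choice, in every arc, of a closed subarc with two properties:
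\begin{itemize}
\item its image under $\hat f^l$ is the graph over $|\xi_1|\le2r$ of a $\frac12$-Lipschitz map with $|\xi_2|\le r/2$;
\item along it, $\hat f^l$ multiplies the differences of $\xi_1$ by at least $4$ in modulus.
\end{itemize}

In the box $|\xi_1|,|\xi_2|\le2r$ we have $D\hat f=\diag(\lambda,\lambda^{-1},1,1)+O(r)$, and the axes are invariant. Along a $1$-Lipschitz graph, one iteration
therefore multiplies the differences of $\xi_1$ by at least $\lambda^{1/2}$, divides $|\xi_2|$ by at least $\lambda^{1/2}$, and replaces
the Lipschitz constant $L$ by at most $\lambda^{-1/2}L+O(r)$. Iterating, and discarding what leaves the box, we get a move of any
sufficiently large length. We call it a \emph{wait}. In the box $|\xi_1|$ grows and $|\xi_2|$ decays geometrically, so $\bc$ varies
by $O(r)$ during a wait, uniformly in its length.

Now take a point of the homoclinic orbit in $\{\xi_2=0,\ |\xi_1|<r\}$, and $l_0$ such that $f^{l_0}$ sends it into $\{\xi_1=0,\ |\xi_2|<r\}$.
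By the inclination lemma \cite[Ch.~2]{PdM}, after a long wait the projection of the graph on the $\xi$ plane is as close as we wish to
$\{\xi_2=0\}$ in Lipschitz norm, uniformly with respect to the arc. By transversality, $\hat f^{l_0}$ maps a small fixed piece of this graph to a graph over a
fixed neighborhood of $\xi_1=0$, with a uniformly bounded Lipschitz constant. We iterate further in the box. By the inclination lemma again,
the graph comes to cover $|\xi_1|\le2r$ and $\xi_2$ tends to zero in Lipschitz norm. The Lipschitz constant of $\bc$ then obeys the rule
$L\mapsto\lambda^{-1/2}L+O(r)$, with no restriction on $L$, because $f$ does not depend on $\bc$.

This gives a second move, which we call a \emph{turn}. If its first and last parts are long enough, its middle part is as close as we wish to the homoclinic
orbit. A turn then changes $\bc_1$ by $\Delta+O(r)$. We fix $r\ll|\Delta|$ and the length of a turn. The length of a wait
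is fixed in Step 4. During both moves the model orbits satisfy $|y|\le y_*-2$.

\smallskip
\emph{Step 3: the moves persist.} A curve $\xi_1\mapsto(\xi,\bc,E,w)$ in $\cD$ is \emph{admissible} if its $(\xi,\bc)$ part is an arc with $|\bc_2(0)|\le r$,
if $E$ is $\sqrt\delta$-Lipschitz, and if $w$ is $1$-Lipschitz. Consider an admissible curve at some time $\tau_0$, choose one of the two moves, and restrict
the curve to the corresponding subarc. Let $T=lT_0+\tau'$, where $\tau'$ is chosen so that the image of the subarc under the model flow at time $T$ has
$\bc_2=0$ at $\xi_1=0$. The correction $\tau'$ is bounded independently of the curve and of the length of a wait.

By A1 and Gronwall's lemma, as long as a solution of \eqref{pert} issued from the restricted curve exists in $\cD$ and $\tau\le\tau_0+T$, its $X$ component
is $O(\delta)$-close to the model solution issued from the corresponding point of the subarc, with $E=E_0$.

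Suppose that all these solutions exist in $\cD$ up to time $\tau_0+T$. We apply Gronwall's lemma to the difference of two of them, using A1, A2 and
$\dot E=\nabla K\cdot G$. As functions of the initial value of $\xi_1$, at time $\tau_0+T$:
\begin{itemize}
\item $X$ differs from its model value by $O(\sqrt\delta)$ in Lipschitz norm;
\item $E$ has Lipschitz constant at most $\sqrt\delta+O(\delta)$;
\item $w$ has Lipschitz constant at most $1+O(\delta)$.
\end{itemize}
The constants depend only on the model and on the two moves. If $\delta$ is small, the final value of $\xi_1$ covers $[-r,r]$, and its differences are at
least $3$ times the initial ones. Using it as the new parameter, we find an admissible curve in the image.

\smallskip
\emph{Step 4: the itinerary.} We start at $\tau=0$ from the curve $\xi_2=0$, $\bc=0$, $E=E_0$, $w=w_0$. At each stage let $\bar\psi$ be the value of $\bc_1$
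at $\xi_1=0$ on the current curve. We wait if $\bar\psi$ is within $1/2$ of $\pi/2+2\pi\Z$, and we turn otherwise.

A turn changes $\bar\psi$ by a number which has the sign of $\Delta$ and a modulus between $|\Delta|/2$ and $1/5$. Hence a run of consecutive turns lasts at most
some time $T'$, which does not depend on the length of a wait. During a wait, Lemma \ref{melnikov} (ii) gives $|\psi-\bar\psi|\le1/4$, so that $\sin\psi\ge1/2$.
We fix the length of a wait so that it lasts at least $5T'$, and then we fix $\delta$. The integral of $\sin\psi-\frac14$ over a run of turns and the
following wait is nonnegative. Therefore \eqref{drift} holds as long as a solution follows the itinerary.

If at some stage a solution issued from the chosen subarc ceases to exist in $\cD$ during the move, this solution, traced back to $\tau=0$, proves the
theorem. Otherwise we obtain a decreasing sequence of nonempty compact subsets of the initial curve, and we take a point in their intersection.
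\end{proof}

\section{Birkhoff normal form}\label{secBNF}

\subsection{Reduction to one field}
From now on we assume \eqref{NI}. We identify a function $z$ on $\T$ with its Fourier coefficients $(z_j)$. We write $z=z^e+z^o$, where $z^e$ contains
the even frequencies and $z^o$ the odd ones. Consider the equation $i\dot z_j=\partial H/\partial\bar z_j$ with $H=P_2+P_4$,
\begin{equation}\label{red}
P_2=\sum_jj^2|z_j|^2,\qquad
P_4=\int_\T\frac a2|z^e|^4+b|z^e|^2|z^o|^2+\frac c2|z^o|^4+d\,\mathrm{Re}\big((z^e\overline{z^o})^2\big).
\end{equation}
It describes an invariant subspace of \eqref{NLS}, as follows.
\begin{itemize}
\item If $(\alpha,\gamma)\ne(0,0)$, we may assume by symmetry that $\alpha\neq0$. We take $u=z^e$, $v=z^o$ and $(a,b,c,d)=(\alpha,\beta,\gamma,0)$.
\item If $\alpha=\gamma=0$, we take $u=(z^e+z^o)/\sqrt2$, $v=(z^e-z^o)/\sqrt2$ and $(a,b,c,d)=(\beta/2,0,\beta/2,-\beta/2)$.
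\end{itemize}
In both cases $|u_j|^2+|v_j|^2=|z_j|^2$, and
\begin{equation}\label{abcd}
a\ne0,\qquad\big(b(a-b)+2d^2,\ b(c-b)+2d^2\big)\ne(0,0).
\end{equation}

Fix $s>0$. Given $N\ge1$ we use the norm
\[
\|z\|=\sum_j(1+|j|/N^2)^s|z_j| ,
\]
which is an algebra norm for convolution. All constants below are independent of $N$.

Let $\cP$ be the class of real valued polynomials
\[
P=\sum_{\bj}P(\bj)\,z_{j_1}\cdots z_{j_p}\bar z_{j_{p+1}}\cdots\bar z_{j_{2p}},\qquad p\ge2,
\]
with bounded coefficients, symmetric in the first $p$ and in the last $p$ indices. We give the first indices the sign $\s_i=+1$ and the last ones the sign $\s_i=-1$.
The sum runs over $\sum\s_ij_i=0$. We write $z_j^+=z_j$ and $z_j^-=\bar z_j$. A monomial is \emph{resonant} if $\Om(\bj)=\sum\s_ij_i^2$ vanishes.

\subsection{The normal form}
The next result is classical (see for instance \cite{BG}). We recall the construction because Appendix \ref{app} uses it.

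\begin{proposition}\label{BNF}
For each integer $R\ge2$ there is a symplectic map $\Phi$, defined on a ball $\|z\|<r_0$, such that $H\circ\Phi=P_2+Z+\cR$ and the following holds.
\begin{enumerate}[(i)]
\item $Z=Z_4+\dots+Z_{2R}$, where $Z_{2p}\in\cP$ is resonant of degree $2p$, and
\[
Z_4=aM_e^2+bM_eM_o+cM_o^2-\frac a2\sum_{j\text{ even}}|z_j|^4-\frac c2\sum_{j\text{ odd}}|z_j|^4 ,
\]
with $M_e=\|z^e\|_{L^2}^2$ and $M_o=\|z^o\|_{L^2}^2$.
\item The vector field of $\cR$ satisfies $\|X_\cR(z)\|\le C\|z\|^{2R+1}$ and $\|DX_\cR(z)\|\le C\|z\|^{2R}$.
\item We have $\|\Phi(z)-z\|\le C\|z\|^3$ and $\|\Phi(z)-z\|_{H^{s'}}\le C_{s'}\|z\|^2\|z\|_{H^{s'}}$ for all $s'\geq0$.
A solution of the new system with smooth data is smooth as long as it stays in the ball.
\end{enumerate}
\end{proposition}

\begin{proof}
By Young's inequality the vector field of $P\in\cP$ is a continuous polynomial map for $\|\cdot\|$, and
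$\|X_P(z)\|_{H^{s'}}\le C_{s'}\|z\|^{2p-2}\|z\|_{H^{s'}}$.

The coefficient of a Poisson bracket $\{P,P'\}$ at $\bj$ is a linear combination, depending only on the degrees, of products $P(\bj')P'(\bj'')$. Here $(\bj',\bj'')$ is a
\emph{splitting} of $\bj$: the signed indices of $\bj$ are divided into two groups, and both groups are completed by the same index, with opposite signs.
This index is determined by the momentum condition. Hence $\cP$ is closed under brackets.

Since $\Om(\bj)$ is an integer, there is $\chi_P\in\cP$, with coefficients of modulus $|P(\bj)/\Om(\bj)|$ on the nonresonant monomials and zero on the others, such that
$P+\{P_2,\chi_P\}$ is the resonant part of $P$. We remove the nonresonant terms of degrees $4,6,\dots,2R$ successively with the time one flows of such
Hamiltonians. The estimates follow from the bounds above and Taylor's formula. Finally, a quartic monomial is resonant only if $\{j_1,j_2\}=\{j_3,j_4\}$, which gives $Z_4$.
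\end{proof}

\begin{remark}\label{ops}
The polynomial $Z$ does not depend on $N$. It is obtained from $P_4$ by finitely many operations of three kinds: linear combination, projection on the
resonant monomials, and $(P,P')\mapsto\{P,\chi_{P'}\}$.
\end{remark}

\subsection{Three resonances with a common mode}
A \emph{block} of type $(n_e,n_o)$ and order $n_e+n_o\ge3$ is a finite set whose elements are called \emph{legs}. Each leg $i$ has a sign $\s_i$ and is labelled even or odd.
For each sign there are $n_e$ even legs and $n_o$ odd legs. One even leg of sign $+$ is distinguished and denoted by $0$.

We shall use a union $\La=\La_1\cup\La_2\cup\La_3$ of three blocks, any two of which meet only in the leg $0$. The blocks $\La_1$ and $\La_2$ have the same type $(m_e,m_o)$
and order $m$. The block $\La_3$ has order $n+1$. It consists of three even legs $0,0',0''$ of signs $+,+,-$, and of $2n-1$ \emph{high} legs, $n$ of sign $-$ and
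$n-1$ of sign $+$. All legs which are not high are \emph{low}. Let $\nu^r\in\Z^\La$ be equal to $\s$ on $\La_r$ and to zero elsewhere, and let
\[
\cL=\Z\nu^1+\Z\nu^2+\Z\nu^3 .
\]
Given an injective map $k:\La\to\Z$, we call the modes $k_i$ \emph{inner} and the other modes \emph{outer}. The \emph{exponent} $\ell\in\Z^\La$ of a monomial is defined
by letting $\ell_i$ be its degree in $z_{k_i}$ minus its degree in $\bar z_{k_i}$.

\begin{proposition}\label{config}
There is a type $(m_e,m_o)$, with $m_o\ge1$ and such that $g=2(am_e+cm_o)$ satisfies $|g|\ge100|a|$, with the following property.
Let $n\ge3$, $R\ge\max(m,n+1)$, and let $\bx^-\in\R^n$, $\bx^+\in\R^{n-1}$ satisfy
\begin{equation}\label{balance}
\sum_i x_i^-=\sum_ix_i^+,\qquad\sum_i(x_i^-)^2=\sum_i(x_i^+)^2 .
\end{equation}
Then there exist a set $\La$ as above, a pair $(\hat\bx^-,\hat\bx^+)$ as close as we wish to $(\bx^-,\bx^+)$, and, for an unbounded set of values of $N$, injective maps
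$k:\La\to\Z$ such that:
\begin{enumerate}[(i)]
\item The parity of $k_i$ is that of the leg $i$. On the low legs $k$ does not depend on $N$. On the high legs of sign $\pm$, $k/N$ tends to $\hat\bx^\pm$.
\item A monomial of $Z$ without outer factor has its exponent in $\cL$. No monomial of $Z$ has exactly one outer factor. If one has exactly two, they are of the form
$z_j\bar z_{j'}$, with $j=j'$ or $j,j'\in\cF$. Here $\cF\subset[-CN^2,CN^2]$ is a set of at most $C$ outer modes.
\item The coefficient $A_r$ of $\prod_{i\in\La_r}z_{k_i}^{\s_i}$ in $Z$ is real. The numbers $A_1,A_2$ are nonzero and independent of $N$, and $|A_3|\ge C^{-1}N^{4-2n}$.
\item A monomial of $Z$ without outer factor, of exponent $l_1\nu^1+l_2\nu^2+l_3\nu^3$ with $l_3\neq0$, has a coefficient $O(N^{4-2n})$.
\end{enumerate}
\end{proposition}

The proof is given in Appendix \ref{app}.

\section{Application to the coupled NLS system}\label{secapp}

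Given $\varrho>0$ and a finite list $\bx$ of real numbers, we set $\mu[\bx]=\varrho\sum_i|x_i|^{2s}\delta_{x_i}$. The main step is the following statement.

\begin{theorem}\label{main}
Let $s,\varrho>0$ and $0<J_0<1/4$. Let $n\geq3$, and let $\bx^-\in\R^n$, $\bx^+\in\R^{n-1}$ satisfy \eqref{balance}. There exist $\hat\bx^\pm$ within $J_0$ of $\bx^\pm$ and,
for an unbounded set of values of $N$, smooth solutions $U^N$ of \eqref{NLS} and times $0<T_N\le N^C$, such that $\sup_{[0,T_N]\times\T}|U^N|\to0$ and
\begin{align*}
\cS_N^s(U^N(0))&\to(1-J_0)\,\mu[\hat\bx^-]+J_0\,\mu[\hat\bx^+],\\
\cS_N^s(U^N(T_N))&\to J_0\,\mu[\hat\bx^-]+(1-J_0)\,\mu[\hat\bx^+].
\end{align*}
\end{theorem}

We put $D=2n+2n/s$, we choose an integer $R\ge m(D+10)$, and we apply Propositions \ref{BNF} and \ref{config}. The amplitudes of the high and of the low modes will be
\[
\eta=\sqrt\varrho\,N^{-s}\qquad\text{and}\qquad\eps=\eta^{1/m}.
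\]
For large $N$ we have $\eta\le\eps^3$ and $\eps^R\le\eta^{D+10}$. We apply Lemma \ref{melnikov} with $\kappa_1=2A_1$ and $\kappa_2=2A_2\rho_*$, where $\rho_*>0$ is small and fixed.
This determines the model, and with it the constants of Theorem \ref{steer}. From now on only $N$ varies.

\subsection{The change of variables}
We write the inner modes as $z_{k_i}=\sqrt{I_i}\,e^{-i\theta_i}$, with $\theta\in\R^\La$, and we set $\phi_r=\nu^r\cdot\theta$. Let $\zeta$ denote the outer modes, and let $h$ be the
restriction of $Z$ to $\{\zeta=0\}$. By Proposition \ref{config} (ii),
\[
h=h_0(I)+h_{12}(I,\phi_1,\phi_2)+h_3(I,\phi_1,\phi_2,\phi_3),
\]
where the three terms collect the monomials of exponent $\sum l_r\nu^r$ with $l=0$, with $l\ne0=l_3$, and with $l_3\neq0$. The Hamiltonian equations of $h$ are
\begin{equation}\label{hameq}
\frac{dI}{dt}=-\sum_r\nu^r\,\partial_{\phi_r}h,\qquad\frac{d\theta}{dt}=\nabla_Ih .
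\end{equation}

\subsubsection{The resonant actions}
The polynomial $h_0$ has bounded coefficients, and $h_0=Z_4+O(|I|^3)$. Put $a_i=a$ on the even legs and $a_i=c$ on the odd ones. Each $\nu^r$ has zero sum on the legs of each parity. Hence
\begin{equation}\label{twist}
\nu^r\cdot\nabla Z_4(I)=-\sum_ia_i\nu^r_iI_i,\qquad
\nu^r\cdot\nabla^2Z_4\,\nu^{r'}=\begin{cases}-g&\text{if }r=r'\le2,\\-a&\text{if }r\ne r'.\end{cases}
\end{equation}
Let $\rho_i=1$ on the low legs, except that $\rho_{0''}=2$ and that $\rho_i=\rho_*$ on two odd legs of $\La_2$ of opposite signs. Consider the actions which are equal to $\eps^2\rho_i$
on the low legs, to $\eta^2$ on the high legs of sign $-$, and to $0$ on the high legs of sign $+$. At this point $\nu^r\cdot\nabla h_0=O(\eps^4)$ for $r=1,2,3$.

In each block we select a low even leg of sign $-$. The derivative of $(\nu^r\cdot\nabla h_0)_r$ with respect to these three actions is $a\,\mathrm{Id}+O(\eps^2)$. Changing
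them by $O(\eps^3)$, we therefore obtain a point $I^*$ such that
\begin{equation}\label{tune}
\big(\nu^r\cdot\nabla h_0(I^*)\big)_{r=1,2,3}=\eta\,(0,\om,\om').
\end{equation}

\subsubsection{Rescaling}
We set $\tau=\eta t$ and
\[
I=I^*+\eta(y_1\nu^1+y_2\nu^2)+\eta^2(J\nu^3+Y),
\]
where $Y$ is orthogonal to $\nu^1,\nu^2,\nu^3$. Let $\theta'$ denote the angles of all the legs except the three selected ones, so that $(\phi,\theta')$ are linear coordinates on $\R^\La$. Let
$\psi=\phi_3$ if $A_3>0$ and $\psi=\phi_3+\pi$ if $A_3<0$. On the outer modes we use the norm
\[
\|\zeta\|_*=\Big(\sum_{j\in\cF}|\zeta_j|^2\Big)^{1/2}+\sum_{j\notin\cF}(1+|j|/N^2)^s|\zeta_j| ,
\]
which is equivalent to $\|\zeta\|$ uniformly in $N$. The variables of Section \ref{secabs} are
\[
X=(y,\phi_1,\phi_2,\psi),\qquad w=(J,Y,\eps\theta',\zeta),
\]
and we take
\[
\cO=\{J_0/2<J<1-J_0,\quad|Y|<\eps^R,\quad\|\zeta\|_*<\eps^R\}.
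\]
The set $\{|y|<y_*\}\times\cO$ is convex, and all the estimates below are uniform on it. There we have $\|z\|=O(\eps)$, and $I_i=\eps^2(\rho_i+o(1))$ on the low legs.
On the high legs, $I_i=\eta^2(J+o(1))$ if the sign is $+$, and $I_i=\eta^2(1-J+o(1))$ if it is $-$.

\subsection{Verification of Hypotheses A1 and A2}
The flow of $P_2$ is an isometry and preserves $Z$. We factor it out, which does not change the moduli $|z_j|$. By Proposition \ref{config} (ii), the equations
for the inner part $z_\La$ and for the outer part become
\begin{equation}\label{split}
\frac{dz_\La}{dt}=X_h(z_\La)+e_1(t,z),\qquad\frac{d\zeta}{dt}=-iB(z_\La)\zeta+e_2(t,z).
\end{equation}
The operator $B$ is Hermitian, and is the direct sum of a matrix on $\cF$ and of a bounded diagonal operator. So the linear part of the second equation preserves $\|\cdot\|_*$.
The terms $e_1,e_2$ come from $X_\cR$ and from the terms of $X_Z$ which are at least quadratic in $\zeta$. They are $O(\eps^{2R})$, and their derivatives in $z$ are $O(\eps^R)$.
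The derivative of $B(z_\La)\zeta$ in $z_\La$ is also $O(\eps^R)$.

Locally the map $z\mapsto(X,w)$ has first and second derivatives $O(\eta^{-2})$, and its inverse has bounded derivative. Thus, in the variables $(X,w)$ and the time $\tau$,
\begin{equation}\label{err}
e_1,e_2\text{ contribute terms }O(\eta^{-3}\eps^{2R})\text{ with Lipschitz constants }O(\eta^{-3}\eps^R).
\end{equation}

We turn to $h$. The derivatives of $\log I_i$ in $(y,J,Y)$ are bounded, and they tend to zero on the low legs. So differentiation in $(X,w)$ does not increase the size of a monomial, and the
following estimates hold with two derivatives in $(X,w)$. First,
\[
\eta^{-1}\big(\nabla h_0(I)-\nabla h_0(I^*)\big)=\nabla^2Z_4\,(y_1\nu^1+y_2\nu^2)+o(1).
\]
The terms of lowest degree in $h_{12}$ are $2A_r\prod_{i\in\La_r}I_i^{1/2}\cos\phi_r$ for $r=1,2$. The others have degree at least $2m+2$ in $z$, and they contain only integer powers of the high actions.
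Since $\eta=\eps^m$ and $m\ge3$,
\[
\eta^{-2}h_{12}=\kappa_1\cos\phi_1+\kappa_2\cos\phi_2+o(1),\qquad\eta^{-1}\nabla_Ih_{12}=O(\eps^{m-2})=o(1).
\]
Finally each monomial of $h_3$ contains all the $2n-1\ge5$ high modes, so
\[
\eta^{-3}h_3=o(1),\qquad\eta^{-1}\nabla_Ih_3=o(1).
\]

We insert these estimates in \eqref{hameq} and use \eqref{twist}, \eqref{tune} and \eqref{err}. We find $dX/d\tau=F(X)+G$, where $G$ and its Lipschitz constant tend to zero. This is Hypothesis A1.

The Lipschitz constants of $dJ/d\tau$ and $dY/d\tau$ tend to zero. That of $d\theta'/d\tau$ is bounded, so that of $d(\eps\theta')/d\tau$ tends to zero. For two solutions,
$\zeta-\tilde\zeta$ solves the isometric linear equation associated with $B(z_\La)$, with a source term $o(1)(|X-\tilde X|+\|w-\tilde w\|)$. Hypothesis A2 follows from Duhamel's formula.

The same expansions give
\begin{equation}\label{energy}
\eta^{-2}\big(h-h_0(I^*)\big)=K(X)+o(1).
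\end{equation}

\subsection{Proof of Theorem \ref{main}}
We take the solution given by Theorem \ref{steer} for $w_0=(J_0,0,0,0)$, and we consider times $\tau<\min(\tau_*,\eta^{-D})$. The flow of $h$ preserves $h$ and $Y$. By \eqref{split} and \eqref{err},
\[
|Y|+\|\zeta\|_*+\eta^{-2}|h(\tau)-h(0)|\le C\eta^{-D-3}\eps^{2R}\le\tfrac12\eps^R .
\]
By \eqref{energy} it follows that $|K-E_0|\le\delta/2$.

We now need the leading term in the equation for $J$. Each monomial of $h_3$ contains all the modes of $\La_3\setminus\{0\}$. Apart from $\prod_{\La_3}z_{k_i}^{\s_i}$ and its conjugate, it has degree at
least $2n+4$, so its modulus is $O(\eps^2)\prod_{\La_3}I_i^{1/2}$. By Proposition \ref{config} (iii) and (iv), its coefficient is $O(|A_3|)$. Set
\[
\upsilon=2\sqrt2\,|A_3|\,\eps^3\eta^{2n-4},\qquad\text{so that}\qquad\eta^{D-3}\le\upsilon=o(1).
\]
The error \eqref{err} is $o(\upsilon)$, and therefore
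\[
\frac{dJ}{d\tau}=\upsilon\,J^{(n-1)/2}(1-J)^{n/2}\big(\sin\psi+o(1)\big).
\]
With \eqref{drift} we obtain
\[
\int_{J_0}^{J(\tau)}\frac{dJ}{J^{(n-1)/2}(1-J)^{n/2}}\ge\upsilon\Big(\frac\tau5-C\Big).
\]
Hence $J\ge3J_0/4$. The left-hand side is bounded, so $\tau_*\le C/\upsilon<\eta^{-D}$. For fixed $N$ the vector field is bounded on $\cD$, so the solution has a limit as $\tau\to\tau_*$, and this limit lies on the
boundary of $\cD$. We have excluded every part of the boundary except one. Thus $J(\tau_*)=1-J_0$.

Let $T_N=\tau_*/\eta\le N^C$. We restore the flow of $P_2$, and we let $U^N$ be the solution of \eqref{NLS} associated with $\Phi(z(t))$. It is smooth because $z(0)$ has finite support, and it is $O(\eps)$ on $[0,T_N]\times\T$.
In $H^s$ the low modes are $O(\eps)$, the outer modes are $O(N^{2s}\eps^R)=o(1)$, and the high modes are bounded. By Proposition \ref{BNF} (iii), $\|\Phi(z)-z\|_{H^s}=O(\eps^2)$.
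So only the high modes of $z$ contribute to the limit of the spectrum. For them $k_i/N\to\hat x_i^\pm$ and $(1+k_i^2)^s\eta^2\to\varrho|\hat x_i^\pm|^{2s}$. This gives the two limits. \qed

\subsection{Proof of the results of the introduction}

\begin{proof}[Proof of Theorem \ref{spectra}]
When $\sup|U|\to0$, the total mass of $\cS^1_N(U)$ is $H+o(1)$, and $\int\sgn\,d\cS_N^{1/2}(U)$ is the momentum $\sum j(|u_j|^2+|v_j|^2)$ up to $o(1)$. This proves that the conditions in (ii) and (iii) are necessary.

By a diagonal argument, the set of pairs such that $\mu_0$ leads to $\mu_1$ is closed. Letting $J_0\to0$ in Theorem \ref{main}, we see that it contains $(\mu[\bx^-],\mu[\bx^+])$ for every $\varrho$ and all lists satisfying
\eqref{balance}. The lengths of the lists do not matter, since we can append zeros.

It remains to approximate $(\mu_0,\mu_1)$ by such pairs. We may assume that both measures are supported in a finite subset of $\R\setminus\{0\}$, that they have the same mass if $s=1$, and that they give
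the same integral to $\sgn$ if $s=\frac12$. In the last case we use the inequality in (iii) to share the atoms at $0$ between the two half-lines. Let $\bx^-$ contain each point $x$ of the support of $\mu_0$ exactly
$\lfloor\mu_0(\{x\})/(\varrho|x|^{2s})\rfloor$ times, and define $\bx^+$ from $\mu_1$ in the same way. Then $\mu[\bx^-]\to\mu_0$ and $\mu[\bx^+]\to\mu_1$ as $\varrho\to0$. The defects
\[
p=\sum x_i^--\sum x_i^+,\qquad e=\sum(x_i^-)^2-\sum(x_i^+)^2
\]
are $O(1/\varrho)$. Moreover $p=O(1)$ if $s=\frac12$, and $e=O(1)$ if $s=1$.

We append to $\bx^+$ a number $M_1$ of copies of $p/M_1$. This cancels $p$ and changes $e$ into $e'=e-p^2/M_1$. To the list with the smaller sum of squares we then append $M_2$ pairs
$\pm(|e'|/2M_2)^{1/2}$. Now \eqref{balance} holds, and the mass added to the measures is
\[
\varrho M_1^{1-2s}|p|^{2s}+\varrho(2M_2)^{1-s}|e'|^s .
\]
We take $M_1=1$ if $s\le\frac12$ and $M_2=1$ if $s\le1$. In the other cases we take $M_1$, and then $M_2$, large enough in terms of $\varrho$. The added mass then tends to zero with $\varrho$.
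\end{proof}

Theorem \ref{growth} is the case $\mu_0=0$, $\mu_1=M^2(\delta_1+\delta_{-1})$.

\begin{proof}[Proof of Corollary \ref{class}]
For each integer $s\geq1$, the scalar and vector Manakov equations have a first integral $\int|\partial_x^sU|^2+q_s$, where $q_s$ is a polynomial in $U$, $\bar U$ and their derivatives of order
less than $s$, with no term of degree less than $4$. This is the classical hierarchy of conservation laws (see \cite{Ma,APT}). Adding the mass, we get a first integral which is equivalent
to $\|U\|_{H^s}^2$ near the origin. Stability follows.

Conversely, assume that the origin is stable. We apply Theorem \ref{growth} to the solutions with only two nonzero components. It shows that $\beta_{pp}=\beta_{qq}=\beta_{pq}$ whenever $p\neq q$ and $\beta_{pq}\ne0$.
Suppose that $\beta_{12},\beta_{23}\ne0$ and $\beta_{13}=0$. Then $u_1=u_3=u/\sqrt2$, $u_2=v$ gives \eqref{NLS} with $(\alpha,\beta,\gamma)=\beta_{12}(\frac12,1,1)$, which is unstable by Theorem \ref{growth}.
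Thus the relation ``$p=q$ or $\beta_{pq}\neq0$'' is transitive, and its classes are the required blocks.
\end{proof}

\appendix
\section{Construction of the three resonances}\label{app}

In this appendix we prove Proposition \ref{config}. For a block $\cI$ of order $n$ we set $\langle k,k'\rangle=\sum_i\s_ik_ik_i'$, $Q(k)=\langle k,k\rangle$, and
\[
W(\cI)=\Big\{k\in\R^\cI:\ k_0=0,\ \sum_i\s_ik_i=0\Big\},\qquad V(\cI)=W(\cI)\cap\{Q=0\}.
\]
On $W(\cI)$ the form $Q$ is nondegenerate, of signature $(n-1,n-1)$, and it has nonzero rational zeros. The cone $V=V(\cI)$ is irreducible, and its nonempty real open subsets are Zariski dense.
We use weak approximation for isotropic quadratic forms \cite[Ch.~6]{Ca}: \emph{for any finite set of primes, $V(\Q)$ is dense in $V(\R)\times\prod_pV(\Q_p)$}. In particular the approximating
rational point may be required to avoid a given proper algebraic subset of $V$.

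\subsection{The tree amplitude}
For $S\subset\cI$ let $\s_S=\sum_{i\in S}\s_i$. The parity of $S$ is that of its number of odd legs. When $\s_S=\pm1$ we set
\[
k_S=\s_S\sum_{i\in S}\s_ik_i,\qquad\Om_S(k)=\s_S\sum_{i\in S}\s_ik_i^2-k_S^2 .
\]
We call $S$ a \emph{cut} if in addition $3\le|S|\le2n-3$. On $V$ we have $\Om_S=\Om_{\cI\setminus S}$. If $S=\{i,i',i''\}$ with $\s_i=\s_{i'}=-\s_{i''}$, then
\begin{equation}\label{triple}
\Om_S=-2(k_i-k_{i''})(k_{i'}-k_{i''}).
\end{equation}

Consider the trees whose leaves are the legs of $\cI$, whose other vertices have degree $4$, and in which each of the $n-2$ internal edges separates a cut from its complement. We give such an edge the weight $1/\Om_S$, where $S$ is this cut.
At a vertex the four branches form a partition of $\cI$ into two sets of sign $+1$ and two sets of sign $-1$. The weight of the vertex is $2a$ if the four sets are even, $2c$ if they are odd,
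$b$ if the two positive sets have different parities, and $2d$ otherwise. These are the coefficients in $P_4$ of the monomials with four distinct indices. The \emph{amplitude} $\cA_\cI(k)$ is the sum over all
trees of the product of the weights.

\begin{lemma}\label{tree}
Let $R\ge n$, and let $k\in V(\cI)$ have distinct integer coordinates with the parities of the legs. If $\Om_S(k)\ne0$ for every cut, then the coefficient of $\prod_iz_{k_i}^{\s_i}$ in $Z$ is $\cA_\cI(k)$.
\end{lemma}

\begin{proof}
We use the standard recursion for tree amplitudes \cite{BeG}. Fix a leg $*$ of sign $-$ and put $\cI'=\cI\setminus\{*\}$. We treat $z^+$ and $z^-$ as independent unknowns, and we introduce commuting parameters
$\xi_i$, $i\in\cI'$, with $\xi_i^2=0$. Let $\xi_S(t)=\prod_{i\in S}\xi_ie^{-i\s_ik_i^2t}$. We look for a formal solution of \eqref{red} of the form
\[
z_j^\s=\sum_{S\subset\cI':\ \s_S=\s,\ k_S=j}g_S\,\xi_S(t),\qquad g_{\{i\}}=1 .
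\]
For $|S|\geq3$ let $f_S$ be the sum of $g_{S_1}g_{S_2}g_{S_3}$ times the vertex weight, over the unordered partitions of $S$ into three sets of sign $\pm1$. The equation is satisfied if $g_S=f_S/\Om_S$ for the cuts and
$g_{\cI'}=-itf_{\cI'}$. Expanding the recursion gives $f_{\cI'}=\cA_\cI(k)$.

Now apply the Taylor series of $\Phi^{-1}$. It is tangent to the identity and commutes with phase rotations and translations. We get a formal solution of the normalized system, of the same form, whose coefficients $g'_S$ are constant
for $S\ne\cI'$, and for which $g'_{\cI'}+it\cA_\cI(k)$ is constant. We claim that $g_S'=0$ for every cut $S\subset\cI'$. If this holds for the smaller cuts, then $\Om_Sg_S'$ is a multiple of the coefficient in $Z$ of
$z_{k_S}^{-\s_S}\prod_{i\in S}z_{k_i}^{\s_i}$. This monomial is not resonant, so the claim follows by induction. The equation for $S=\cI'$ now says that $i\,dg'_{\cI'}/dt$ is the coefficient of $\prod_{i\in\cI}z_{k_i}^{\s_i}$ in $Z$.
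\end{proof}

\subsection{The amplitudes do not vanish}
We begin with the type $(2,1)$. Give the legs of sign $+$ the frequencies $0,4,5$ and those of sign $-$ the frequencies $2,6,1$. There are nine trees, indexed by the choice of two positive legs and one negative leg.
Their contributions are
\[
\begin{array}{c|ccc}
&2&6&1\\\hline
\{0,4\}&2ab/8&-2ab/24&4d^2/6\\
\{0,5\}&b^2/12&-b^2/12&2ab/8\\
\{4,5\}&-b^2/12&-b^2/4&-2ab/24
\end{array}
\]
and their sum is $\frac13(b(a-b)+2d^2)$. Subtracting $5$ from all the frequencies exchanges the parities and gives $\frac13(b(c-b)+2d^2)$ for the type $(1,2)$. By \eqref{abcd} one of these two numbers is not zero.

To raise the order, let $\cI^+$ be the block obtained from $\cI$ by adding two even legs $0',0''$ of signs $+,-$. The legs $0,0',0''$ are low and the other $2n-1$ legs are high. We regard
$W=W(\cI)$ as a subspace of $W(\cI^+)$, by extension by zero.

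Let $S$ be a cut of $\cI$ or of $\cI^+$ such that both $S$ and its complement contain at least two high legs. This is automatic for a cut of $\cI$. On $W$ the form $\Om_S$ involves between $2$ and $2n-3$ coordinates,
which are independent, and it has nonzero cross terms. So it is not zero, and its rank is less than $\dim W=2n-2$. In particular it is not a multiple of $Q$, and it does not vanish identically on $V(\cI)$.
We call $\hat k\in V(\cI)$ \emph{regular} if $\Om_S(\hat k)\ne0$ for all these cuts and $\cA_\cI(\hat k)\neq0$. If the rational function $\cA_\cI$ is not identically zero, the regular points form a nonempty Zariski open set.

\begin{lemma}\label{raise}
Let $\hat k\in V(\cI)$ be rational and regular. Let $k^0\in V(\cI^+)$ be an integer point whose three low coordinates are distinct and such that $\langle k^0,\hat k\rangle\ne0$. Let $M\ge1$ be an integer. For an unbounded set of
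$N>0$ there is an integer point $k\in V(\cI^+)$ such that
\[
k=k^0\text{ on the low legs},\qquad k\equiv k^0\pmod M,\qquad k=N\hat k+O(\sqrt N).
\]
Moreover $\Om_S(k)\neq0$ for every cut of $\cI^+$ and, with $S_0=\{0,0',0''\}$,
\begin{equation}\label{soft}
\cA_{\cI^+}(k)=\Big(\frac{2a}{\Om_{S_0}(k^0)}\,\cA_\cI(\hat k)+o(1)\Big)N^{4-2n}.
\end{equation}
\end{lemma}

\begin{proof}
Since $n\geq3$, the form $Q$ takes both signs on the orthogonal of $\hat k$ in $W$. We choose there a rational vector $f$ with $Q(f)\langle k^0,\hat k\rangle<0$, and we apply an Eichler transformation to $k^0$:
\[
k=k^0+t\big(\langle k^0,\hat k\rangle f-\langle k^0,f\rangle\hat k\big)+N\hat k,\qquad N=-\tfrac12t^2Q(f)\langle k^0,\hat k\rangle .
\]
Then $Q(k)=2N\langle k^0,\hat k\rangle+t^2\langle k^0,\hat k\rangle^2Q(f)=0$. The first assertions hold when $t$ runs over the large multiples of a suitable integer.

If both sides of a cut contain at least two high legs, then $\Om_S(k)=N^2(\Om_S(\hat k)+o(1))$ has size $N^2$. Otherwise one side has at most four legs, hence exactly three. It is either $S_0$,
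for which $\Om_{S_0}(k)=\Om_{S_0}(k^0)\neq0$, or a set of two low legs and one high leg, for which $|\Om_S(k)|\ge N/C$ by \eqref{triple}. (The high coordinates of $\hat k$ are nonzero, by regularity and \eqref{triple} applied to the cuts with one low leg and two high legs.)

A tree has at most one edge of this exceptional kind. Indeed two distinct triples cut off by edges are disjoint, and there are only three low legs. Hence a tree which does not contain the cut $S_0$ contributes $O(N^{-2(n-2)-1})$.
In a tree which contains it, we replace the three low legs and their vertex, of weight $2a$, by the single leg $0$. This is a bijection onto the trees of $\cI$, and \eqref{soft} follows.
\end{proof}

The conditions on $k^0$ exclude finitely many hyperplanes, so they can be satisfied. Since $a\ne0$, the lemma shows that $\cA_\cI\not\equiv0$ implies $\cA_{\cI^+}\not\equiv0$. By induction, there is $m_o\in\{1,2\}$ such that
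\emph{the amplitude of every block of type $(n_e,m_o)$ is not identically zero}. We fix $m_e$ so large that $|2(am_e+cm_o)|\ge100|a|$.

\subsection{Exclusion of the other resonances}
Let $\La_1,\La_2$ have type $(m_e,m_o)$. Let $\cI$ have type $(n-m_o,m_o)$, and let $\La_3=\cI^+$. Since $k_0=0$ in each block, we may regard
\[
V_\La=V(\La_1)\times V(\La_2)\times V(\La_3)\quad\subset\quad W_\La=W(\La_1)\times W(\La_2)\times W(\La_3)
\]
as subsets of $\R^\La$. For $\ell\in\Z^\La$ we put $[\ell]=\sum_i\ell_i$ and
\[
D_\ell(k)=[\ell]\sum_i\ell_ik_i^2-\Big(\sum_i\ell_ik_i\Big)^2 .
\]
This form is unchanged when a constant is added to all the $k_i$. On $V_\La$ it depends only on the class of $\ell$ modulo $\cL$. We write $\N=\{0,1,2,\dots\}$.

\begin{lemma}\label{negative}
If $[\ell]\ge0$ and $\ell\notin\N^\La+\cL$, there is an integer point $k^\ell\in V_\La$ with $D_\ell(k^\ell)<0$.
\end{lemma}

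\begin{proof}
Adding multiples of the $\nu^r$, we may assume that the minimum of $\ell$ over the legs of sign $-$ of $\La_r$ is zero, and is attained at a leg $i_r$. Then $\ell_i<0$ for some leg $i$ of sign $+$. If $i\in\La_r\setminus\{0\}$,
let $k^\ell$ be the indicator function of $\{i,i_r\}$. If $i=0$, let $k^\ell+1$ be the indicator function of $\{0,i_1,i_2,i_3\}$. In both cases $k^\ell\in V_\La$ and $D_\ell(k^\ell)=[\ell]\ell_i-\ell_i^2<0$.
\end{proof}

A negative integer is a quadratic nonresidue modulo infinitely many primes. For the finitely many $\ell$ as in Lemma \ref{negative} with $\sum|\ell_i|\le2R$, we choose distinct odd primes $p_\ell$ such that
$D_\ell(k^\ell)$ is a nonresidue modulo $p_\ell$. We then make three choices.
\begin{enumerate}
\item By \eqref{balance}, the pair $(\bx^-,\bx^+)$ defines a point of $V(\cI)$. We choose near it a rational regular point $\hat k=(\hat\bx^-,\hat\bx^+)$, which also satisfies the Zariski open condition \eqref{generic} below.
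\item By weak approximation we choose a rational point $k^0\in V_\La$ which is congruent to $k^\ell$ modulo each $p_\ell$, and to the indicator function of the odd legs modulo $2$. We require that its components in
$V(\La_1)$ and $V(\La_2)$ be regular, and that its third component avoid the hyperplanes excluded in Lemma \ref{raise}. We multiply $k^0$ by the least common denominator of its coordinates, which is prime to $M=2\prod p_\ell$.
This preserves the parities, and each $D_\ell(k^0)$ remains a nonresidue modulo $p_\ell$.
\item We define $k$ by replacing the third component of $k^0$ with the point given by Lemma \ref{raise}.
\end{enumerate}
Since $k\equiv k^0\pmod M$, we have, whenever $\sum|\ell_i|\le2R$ and $[\ell]\ge0$,
\begin{equation}\label{square}
D_\ell(k)\text{ is the square of an integer}\quad\Longrightarrow\quad\ell\in\N^\La+\cL .
\end{equation}

\begin{proof}[Proof of Proposition \ref{config} (i), (ii) and (iii)]
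Let $(\mathbf e_i)$ be the canonical basis of $\Z^\La$. If $k_i=k_{i'}$, then \eqref{square} gives $\mathbf e_i-\mathbf e_{i'}\in\cL$, so $i=i'$. Thus $k$ is injective. Item (i) holds by construction,
and (iii) follows from Lemmas \ref{tree} and \ref{raise}.

Consider a resonant monomial of degree at most $2R$, with exponent $\ell$ and with at most two outer factors. Up to conjugation there are four cases.
\begin{itemize}
\item There is no outer factor. Then $[\ell]=0$ and $D_\ell(k)=0$, so $\ell\in\cL$.
\item The outer factor is $\bar z_j$. Then $[\ell]=1$ and $D_\ell(k)=0$, so $\ell\in\mathbf e_i+\cL$. Hence $j=k_i$, a contradiction.
\item The outer factors are $\bar z_j\bar z_{j'}$. Then $[\ell]=2$ and $D_\ell(k)=(j-j')^2$, so $\ell\in\mathbf e_i+\mathbf e_{i'}+\cL$. Hence $j+j'=k_i+k_{i'}$ and $j^2+j'^2=k_i^2+k_{i'}^2$.
This gives $\{j,j'\}=\{k_i,k_{i'}\}$, a contradiction.
\item The outer factors are $z_j\bar z_{j'}$. Then $j'-j=\sum\ell_ik_i$ and $j'^2-j^2=\sum\ell_ik_i^2$. If $j\ne j'$, the pair $(j,j')$ is determined by $\ell$ and is $O(N^2)$. We let $\cF$ be the set of the modes which occur in these pairs.
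\end{itemize}
This proves (ii).
\end{proof}

\subsection{Size of the higher order coefficients}
It remains to prove (iv). We count the large divisors by means of the rank of a quadratic form.

A \emph{formal monomial} is a signed tuple $\bL=(L_1,\dots,L_{2p})$ of linear forms on $W_\La$, with integer coefficients, such that $\sum\s_iL_i=0$. Evaluation at $k$ gives a tuple of indices $\bL(k)$.
We attach to $\bL$ the quadratic form
\[
\cE_\bL=\sum_i\s_iL_i^2\quad\text{restricted to }W=W(\cI)\subset W_\La .
\]
Then $\Om(\bL(k))=N^2(\cE_\bL(\hat k)+o(1))$. Formal monomials can be split as in the proof of Proposition \ref{BNF}. This operation commutes with evaluation, and a splitting $(\bL',\bL'')$ of $\bL$ satisfies
$\cE_\bL=\cE_{\bL'}+\cE_{\bL''}$.

An inner monomial of exponent $\sum l_r\nu^r$ is the value at $k$ of a formal monomial made of coordinate functions, for which $\cE_\bL=l_3Q$. Let $\mathcal M$ be the set of these formal monomials, up to degree $2R$,
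and of all those obtained from them by repeated splitting. A splitting shortens the tuples, so $\mathcal M$ is finite. It depends only on $\La$ and $R$. The additional condition that we impose on $\hat k$ is
\begin{equation}\label{generic}
\cE_\bL(\hat k)\ne0\quad\text{for all $\bL\in\mathcal M$ such that $\cE_\bL$ is not a multiple of $Q$.}
\end{equation}

\begin{lemma}\label{rank}
Every polynomial $P$ obtained from $P_4$ by the operations of Remark \ref{ops} satisfies
\[
|P(\bL(k))|\le C\min\big(1,N^{2-\rk\cE_\bL}\big)\qquad\text{for all }\bL\in\mathcal M .
\]
\end{lemma}

\begin{proof}
All the coefficients are bounded, so only the second bound is at stake. For a tuple of length four, $\cE_\bL=-2(L_1-L_3)(L_2-L_3)$ has rank at most two. This settles the case of $P_4$. Linear combinations and projections preserve the bound.

Assume that it holds for $P$ and $P'$. The coefficient of $\{P,\chi_{P'}\}$ at $\bL(k)$ is bounded by a finite sum of terms
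\[
C\,\frac{|P(\bL'(k))|\,|P'(\bL''(k))|}{|\Om(\bL''(k))|},\qquad|\Om(\bL''(k))|\ge1 .
\]
If $\cE_{\bL''}=0$, then $\cE_{\bL'}=\cE_\bL$, and the bound for $P$ suffices. If $\cE_{\bL''}$ is a nonzero multiple of $Q$, it has maximal rank, and the bound for $P'$ suffices. In the remaining case
\eqref{generic} shows that the divisor has size $N^2$. The term is then $O(N^{2-\rk\cE_{\bL'}-\rk\cE_{\bL''}})$, and we conclude because the rank is subadditive.
\end{proof}

If $l_3\ne0$, the form $l_3Q$ has rank $2n-2$. Lemma \ref{rank}, applied to the homogeneous parts of $Z$, gives the bound $O(N^{4-2n})$. This is (iv), and the proof of Proposition \ref{config} is complete. \qed

\end{document}
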